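\documentclass[12pt]{article}

\usepackage{amsthm, amssymb, amstext}
\usepackage[fleqn]{amsmath}

\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\N{\mathcal{N}}
\def\T{\mathcal{T}}
\def\E{\mathbb{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{A proof of Kalai's conjecture for intersecting triangulations of large polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A family $\A$ of triangulations of a convex $n$-gon is \emph{intersecting} if any two of its members have a diagonal in common. Kalai (2012) conjectured that such a family has at most $C_{n-3}$ members, where $C_m$ is the $m$th Catalan number. We prove this for all sufficiently large $n$. The bound is attained only by the families of all triangulations that contain a fixed diagonal cutting off a single vertex.
\end{abstract}

Write $[n]$ for $\{1,\dots,n\}$, and place its elements clockwise on a circle. A subset of $[n]$ is \emph{separated} if it has no two neighbouring elements, and $[n]_1^{(r)}$ stands for the family of separated sets of size $r$. A family of sets is \emph{intersecting} if no two of its members are disjoint.

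When is a largest intersecting subfamily of a given family obtained by fixing an element? By the Erd\H{o}s--Ko--Rado Theorem \cite{ekr}, this happens for the family of all $r$-element subsets of $[n]$ if $n\ge 2r$. Talbot \cite{talbot} showed that it happens for $[n]_1^{(r)}$ for every $r$, and Borg and Feghali \cite{bf} found a short proof. These are theorems about the independent sets of an edgeless graph and of a cycle, and the question for other graphs was raised in \cite{hst, ht}. General results, such as that of Kupavskii \cite{kupavskii}, require $r$ to be much smaller than the size of every maximal independent set. Talbot's theorem has no such restriction.

A well-known problem in which the independent sets are as large as possible comes from the same circle. The sets in $[n]_1^{(2)}$ are the diagonals of the convex polygon with vertex set $[n]$. If two diagonals are declared adjacent when they cross, then the maximal independent sets are the \emph{triangulations}. They form a family $\T_n$ of size $C_{n-2}$, where $C_m=\frac{1}{m+1}\binom{2m}{m}$. The diagonal $\{v-1,v+1\}$ is the \emph{ear} at $v$. The family $\T_n(v)$ of triangulations that contain it is intersecting and has size $C_{n-3}$. Kalai \cite{kalai} conjectured that no intersecting subfamily of $\T_n$ is larger. We prove this for all but finitely many $n$.

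\begin{theorem}\label{thm:main}
There is an integer $n_0$ such that, if $n\ge n_0$ and $\A$ is an intersecting subfamily of $\T_n$, then
\[ |\A|\le C_{n-3}, \]
and equality holds if and only if $\A=\T_n(v)$ for some $v\in[n]$.
\end{theorem}

Our proof uses compactness and gives no value for $n_0$, so it does not settle the conjecture for every $n$.

Note that $C_{n-3}/C_{n-2}$ decreases to $1/4$. Every diagonal crosses its rotation by one step, so a triangulation is disjoint from its rotation. This gives $|\A|\le C_{n-2}/2$, about twice the conjectured bound. Olarte, Santos, Spreer and Stump \cite{osss} extended the conjecture to pure flag complexes without boundary and proved the extension up to dimension three, which covers $n\le 7$. Leader and Tan \cite{lt} recently obtained the bound when the common diagonals are required to lie in certain prescribed sets, using the proof of Kleitman's conjecture by Chang, Liu and Liu \cite{cll}. We know of no earlier proof even of the bound $(1+o(1))C_{n-3}$ for arbitrary intersecting families.

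We first prove an approximate result, and then an expansion property that makes it exact.

\begin{theorem}\label{thm:stability}
For every $\varepsilon>0$ there is $\delta>0$ such that, if $n$ is sufficiently large and $\A\subseteq\T_n$ is intersecting with $|\A|\ge(1/4-\delta)C_{n-2}$, then $|\A\setminus\T_n(v)|\le\varepsilon C_{n-2}$ for some $v\in[n]$.
\end{theorem}

\begin{theorem}\label{thm:expansion}
There is $\varepsilon_0>0$ such that, if $n$ is sufficiently large, $\B\subseteq\T_n\setminus\T_n(v)$ and $0<|\B|\le\varepsilon_0C_{n-2}$, then more than $|\B|$ members of $\T_n(v)$ are disjoint from some member of $\B$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose $|\A|\ge C_{n-3}$. By Theorem \ref{thm:stability}, there is $v$ such that $\B=\A\setminus\T_n(v)$ has size at most $\varepsilon_0C_{n-2}$. If $\B\ne\emptyset$, then Theorem \ref{thm:expansion} gives $|\T_n(v)\setminus\A|>|\B|$, so $|\A|<C_{n-3}$. Therefore, $\B=\emptyset$ and $\A=\T_n(v)$.
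\end{proof}

The main idea is to encode a triangulation by a cyclic word of $2n$ signs, in such a way that a uniformly random triangulation arises from a mild reweighting of independent signs. The encoding extends the canopy of a binary tree (see \cite{pv}). Apart from rare exceptions, a common diagonal of two triangulations forces their words to share both a plus and a minus. The constant $1/4$ then comes from the classical bound for intersecting families whose complements are also intersecting \cite{dl, seymour}, and we use the standard proof of that bound by Harris's inequality. To make this precise we adapt the junta method of Dinur, Friedgut and Regev \cite{dfr}. Theorem \ref{thm:expansion} is proved by a letter-by-letter coupling in the style of Marton \cite{marton}.

Throughout, $n$ is large, vertices are taken modulo $n$, and logarithms are natural. We often use $C_m=\Theta(4^mm^{-3/2})$.

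\bigskip

We begin with the encoding. \emph{Side} $i$ of the polygon joins the vertices $i$ and $i+1$. The vertices and the sides are the $2n$ \emph{positions}. A \emph{word} $\omega$ puts a letter $y_i\in\{+,-\}$ on each vertex $i$ and a letter $x_i\in\{+,-\}$ on each side $i$, so that it reads $y_1x_1y_2x_2\cdots y_nx_n$ around the circle. The letters of a word $\omega'$ are written $y_i'$ and $x_i'$. We identify the letters with $\pm1$ and write $s(\omega)$ for their sum. For $a\neq b$, the \emph{arc} $[a,b]$ is the clockwise path from $a$ to $b$. Its \emph{length} is its number of sides, and its \emph{text} is $x_ay_{a+1}x_{a+1}\cdots y_{b-1}x_{b-1}$.

Let $\tau$ be a triangulation of the region between $[a,b]$ and the segment $ab$, and let $\sigma\in\{+,-\}$. If the arc has length $1$, let $c(\tau,\sigma)=\sigma$. Otherwise, the triangle on $ab$ has an \emph{apex} $v$, and $\tau$ induces triangulations $\tau_1$ on $[a,v]$ and $\tau_2$ on $[v,b]$. We then let
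\[ c(\tau,\sigma)=c(\tau_1,+)\;\sigma\;c(\tau_2,-). \]
Such a text is a \emph{code} of \emph{sign} $\sigma$. There are at most $2C_{\ell-1}$ codes on an arc of length $\ell$.

\begin{lemma}\label{lem:code}
A code of sign $\sigma$ on an arc of length $\ell$ has sum $\sigma$. If $\ell\ge2$, then it begins with $+$ and ends with $-$. If $\ell\ge3$, then it neither begins with ${+}{-}{-}$ nor ends with ${+}{+}{-}$.
\end{lemma}

\begin{proof}
The first two statements are immediate by induction. Suppose $\ell\ge3$. If $[a,v]$ has length $1$, then the code begins with ${+}\sigma{+}$. If it has length $2$, then the code begins with ${+}{+}{-}$. Otherwise we apply induction. The other end is symmetric.
\end{proof}

A \emph{scheme} consists of a set of $k\ge4$ vertices, called the \emph{core}, a triangulation on each of the $k$ \emph{core arcs} between consecutive core vertices, and a letter on each core vertex, not all of these letters being $-$. Its word is obtained by writing the code of sign $+$ on each core arc. The sum of this word is twice the number of core vertices with the letter $+$. By Lemma \ref{lem:code},
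\begin{equation}\label{eq:corevertex}
x_a=+\quad\text{and}\quad x_ay_{a+1}x_{a+1}\ne{+}{-}{-}\quad\text{for each core vertex $a$.}
\end{equation}

\begin{lemma}\label{lem:scheme}
Every word $\omega$ is the word of at most one scheme, and of exactly one if $s(\omega)\ge8$. If $x_{v-1}=+$ and $x_v=-$, then that scheme contains the triangle $\{v-1,v,v+1\}$.
\end{lemma}

\begin{proof}
Consider a scheme. A vertex $v$ outside the core is the apex of exactly one triangle $avb$. Then $x_{v-1}$ is the last letter of a code of sign $+$ on $[a,v]$, and $x_v$ is the first letter of a code of sign $-$ on $[v,b]$. Hence $(x_{v-1},x_v)=(+,-)$ if and only if $a=v-1$ and $b=v+1$. Together with \eqref{eq:corevertex}, this proves the second statement.

For the first, we use induction on the number of vertices. A triangle has no scheme and no word of sum at least $8$. If $(x_{v-1},x_v)=(+,-)$ for some $v$, delete $v$ and put the letter $y_v$ on the new side. This preserves the sum, and deleting the triangle $\{v-1,v,v+1\}$ is a bijection from the schemes of the old word to those of the new one. If there is no such $v$, then the side letters are all equal and the core must contain every vertex. Thus there is at most one scheme. If also $s(\omega)\ge8$, then the side letters are $+$ and the scheme exists.
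\end{proof}

Let $k(\omega)$ be the size of the core of $\omega$, with $k(\omega)=0$ if $\omega$ has no scheme. If we vary only the letters on the core, then the average of $s$ is at least $k$. For a uniformly random word we therefore have $\E k\le\E|s|\le\sqrt{2n}$, and by rotational symmetry
\begin{equation}\label{eq:coreprob}
\Pr(v\text{ is a core vertex})\le\sqrt{2/n}\quad\text{for each $v$.}
\end{equation}

A word \emph{fits} $T\in\T_n$ if it has a scheme and $T$ is obtained from that scheme by triangulating the polygon spanned by the core. The diagonals added in this step are \emph{inner}. Every other diagonal of $T$ is \emph{outer}: its ends can be named $a$ and $b$ so that $[a,b]$ lies in a core arc and its text is a code.

An ordered pair $(a,b)$ of non-adjacent vertices is \emph{permitted} by a word if $x_a=+$ and, in the case $y_{a+1}=-$, we have $x_{a+1}=-$ exactly when $b=a+2$. By Lemma \ref{lem:code}, $(a,b)$ is permitted whenever the text of $[a,b]$ is a code. By \eqref{eq:corevertex}, if $ab$ is an inner diagonal, then $(a,b)$ is permitted unless $b=a+2$ and the core vertex $a+1$ has the letter $-$. A word \emph{describes} $T$ if it fits $T$ and permits both orderings of each inner diagonal. Directly from the definition, if $(a,b)$ is permitted by both $\omega$ and $\omega'$, then
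\begin{equation}\label{eq:both}
x_a=x_a'=+,\quad\text{and}\quad y_{a+1}=y'_{a+1}=-\ \text{ implies }\ x_{a+1}=x'_{a+1}.
\end{equation}

Given two words $\omega$ and $\omega'$, call side $i$ an \emph{agreement} if $x_i=x_i'$. An agreement $i$ is \emph{guarded} if $y_i=y_i'=+$, $y_{i+1}=y_{i+1}'=-$, and neither $i-1$ nor $i+1$ is an agreement.

\begin{lemma}\label{lem:common}
If $\omega$ and $\omega'$ describe two triangulations that have a common diagonal, then one of the following holds.
\begin{enumerate}
\item[\rm(a)] Some side $a$ is an unguarded agreement, and the vertex $a$ is in the core of $\omega$ or of $\omega'$.
\item[\rm(b)] The text of some arc of length at least $2$ is a code in both words, and the first and last sides of the arc are unguarded agreements.
\item[\rm(c)] For some $a$ and $b$, the text of $[a,b]$ in $\omega$ and the text of $[b,a]$ in $\omega'$ are codes.
\end{enumerate}
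\end{lemma}

\begin{proof}
If the diagonal is inner for one of the words, then one of its orderings is permitted by both, and (a) follows from \eqref{eq:both}. Suppose that it is outer for both words and that (c) fails. Then the same arc $[a,b]$ carries a code in both words. Side $a$ is an unguarded agreement by \eqref{eq:both}, and $x_{b-1}=x_{b-1}'=-$. If side $b-1$ were guarded, then one of the two codes would end with ${+}{+}{-}$. The arc would then have length $2$, and the other code would begin with $-$, contrary to Lemma \ref{lem:code}.
\end{proof}

A \emph{strip} is a triangulation of a $k$-gon, $k\ge4$, whose dual tree is a path. It has two \emph{tips}, the vertices that lie on none of its diagonals. There are $\binom{k-4}{d-2}$ strips with two given tips that are $d$ sides apart, and hence $k2^{k-5}$ strips in all. Any two triangles of $T\in\T_n$ are joined by a path in the dual tree, so $T$ contains exactly $\binom{n-2}{2}$ strips. A strip in $T$ and letters on its vertices, not all $-$, determine a word that fits $T$. If both tips have the letter $+$, then this word describes $T$.

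For $\A\subseteq\T_n$, let $f_\A$ be the indicator function of the set of words that describe some member of $\A$.

\begin{lemma}\label{lem:sample}
There is a random pair $(T,\omega)$, with $T$ uniform on $\T_n$ and $\omega$ fitting $T$, such that the following holds. If $\A\subseteq\T_n$ and $B$ is a set of words determined by a bounded number of positions, then
\[ \Pr(\omega\in B)=\E[1_B]+o(1),\qquad \Pr(T\in\A,\ \omega\in B)\le K\sqrt{\E[f_\A1_B]}+o(1), \]
where the expectations are over uniform words and $K$ is an absolute constant.
\end{lemma}

\begin{proof}
Choose $T$ and a strip in $T$ uniformly. Give the letter $+$ to a uniformly random vertex of the strip, and independent uniform letters to its other vertices. A scheme with $k$ core vertices, $p$ of which have the letter $+$, is obtained with probability
\[ \frac{k2^{k-5}}{C_{n-2}\binom{n-2}{2}}\cdot\frac{p}{k2^{k-1}}, \]
which is proportional to $s=2p$. By Lemma \ref{lem:scheme}, the density $\psi$ of $\omega$ with respect to the uniform measure is proportional to a function that differs from $\max\{s,0\}$ by at most $6$. This function has mean $\Theta(\sqrt n)$. Hence $\E\psi^2=O(1)$, and changing one letter changes $\psi$ by $O(n^{-1/2})$. This proves the first estimate.

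By \eqref{eq:coreprob} and the Cauchy--Schwarz inequality, with probability $1-o(1)$ none of the positions that determine $B$ is a core vertex of $\omega$. In that case, the event $\omega\in B$ depends only on $T$ and the strip. Given these, both tips have the letter $+$ with probability at least $1/4$. Therefore,
\[ \Pr(T\in\A,\ \omega\in B)\le4\E[\psi f_\A1_B]+o(1), \]
and we apply the Cauchy--Schwarz inequality again.
\end{proof}

\bigskip

We next collect the analytic tools for Theorem \ref{thm:stability}. For $f\colon\{+,-\}^V\to[0,1]$, let $\hat f(S)$, $S\subseteq V$, be its Fourier--Walsh coefficients. Call $f$ \emph{$m$-regular} if
\[ \sum_{S\ni i,\ |S|\le m}\hat f(S)^2\le\frac1m\quad\text{for each $i\in V$.} \]
This property is preserved by decreasing $m$, by averaging over some of the variables, and by adding dummy variables. We use Bonami's inequality, which states that $\E h^4\le9^d(\E h^2)^2$ if $h$ has degree at most $d$ (see \cite{odonnell}). We also use Harris's inequality \cite{harris}, which states that $\Pr(U\cap L)\le\Pr(U)\Pr(L)$ for an increasing event $U$ and a decreasing event $L$ under a product measure. The one deep ingredient is the following consequence of the invariance principle of Mossel, O'Donnell and Oleszkiewicz \cite{moo}.

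\begin{theorem}[Dinur, Mossel, Regev \cite{dmr}]\label{thm:dmr}
Fix a symmetric, irreducible, aperiodic Markov chain on $\{+,-\}^b$ and $\varepsilon>0$. There are $m$ and $c>0$ with the following property. Let $\xi$ be uniform on $(\{+,-\}^b)^N$, and let $\xi'$ be obtained by making one step of the chain independently in each of the $N$ blocks. If $f$ and $g$ take values in $[0,1]$ and have means at least $\varepsilon$, and $f$ is $m$-regular, then $\E[f(\xi)g(\xi')]\ge c$.
\end{theorem}

This is a special case of \cite[Theorem 3.1]{dmr}. The hypothesis there is that, for a suitable $d$, each block has small degree-$d$ influence on at least one of the two functions. If $m\ge bd$, then this influence on $f$ is at most $b/m$.

A set $J$ of positions is \emph{closed} if it contains side $n$ and, with each vertex, the two sides at that vertex. For a function $f$ on words and $\alpha\in\{+,-\}^J$, let $f_\alpha$ be the function of the remaining letters obtained by fixing $\alpha$ on $J$. The next lemma is a standard regularity argument (compare \cite{jones}).

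\begin{lemma}\label{lem:regularity}
Let $f$ be a function on words with values in $[0,1]$. For every $m$, each set $J_0$ of positions lies in a closed set $J$, of size bounded in terms of $m$ and $|J_0|$, such that $f_\alpha$ is $m$-regular for all but at most a $1/m$ fraction of the $\alpha\in\{+,-\}^J$.
\end{lemma}

\begin{proof}
The quantity
\[ \Phi(J)=\sum_S2^{-|S\setminus J|}\hat f(S)^2=\E_\alpha\sum_S2^{-|S|}\hat f_\alpha(S)^2 \]
lies in $[0,1]$. Start with the smallest closed set containing $J_0$. If the conclusion fails, add a violating position for each irregular $f_\alpha$, and close the resulting set. For each such $\alpha$, the weight of every $S$ that contains its violating position is at least doubled, and no weight decreases. Thus $\Phi$ increases by at least $2^{-m}m^{-2}$, and this can happen at most $2^mm^2$ times.
\end{proof}

Given a closed set $J$ and $\alpha,\beta\in\{+,-\}^J$, we define a random pair $(\omega,\omega')$ of words that extend $\alpha$ and $\beta$, respectively. Choose one side at random from each pair $\{2j-1,2j\}$, $1\le j\le n/2$, and let $R$ be the set of chosen sides outside $J$. On each side $i\notin R\cup J$, let $x_i$ be uniform and let $x_i'=-x_i$.

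The maximal runs of consecutive sides in $R$ have one or two sides. A run and the vertices of its sides form a \emph{group}. The groups are pairwise disjoint, and they avoid $J$ because $J$ is closed. Adding two dummy letters to each group that has only one side, we may write the letters of every group as $y_ix_iy_{i+1}x_{i+1}y_{i+2}$. In $\omega$ these letters are uniform. We obtain those of $\omega'$ by making one of the following moves, each with probability $1/2$, independently in each group.
\begin{itemize}
\item Negate both side letters and resample the three vertex letters.
\item Keep the vertex letters, and negate each side letter $x_j$ unless $(y_j,y_{j+1})=(+,-)$.
\end{itemize}
All remaining vertex letters of $\omega$ and $\omega'$ are independent and uniform.

These moves define a symmetric Markov chain on $\{+,-\}^5$. The first move sets the vertex letters arbitrarily, and the second can negate either side letter alone. Hence the chain is irreducible. It is also aperiodic, because negating each side letter alone once and making the first move three times gives a closed walk of length $5$.

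Each of $\omega$ and $\omega'$ is uniform outside $J$. Every agreement outside $J$ is guarded unless it is next to an agreement in $J$.

\begin{lemma}\label{lem:counting}
For every $\varepsilon>0$ there are $m$ and $c>0$, independent of $n$ and $J$, such that the following holds. If $f$ and $f'$ are $m$-regular functions of the letters outside $J$, with values in $[0,1]$ and means at least $\varepsilon$, then $\E[f(\omega)f'(\omega')]\ge c$.
\end{lemma}

\begin{proof}
Let $z$ be the list of letters of $\omega$ on the sides outside $R\cup J$, and let $f_{R,z}$ be obtained from $f$ by fixing them.

We first find $\varepsilon'>0$, depending only on $\varepsilon$, such that $f_{R,z}$ has mean at least $\varepsilon'$ with probability at least $0.9$. Regard the two letters of a pair of sides and the choice made in that pair as a block of three bits, with dummy letters for the sides in $J$. Consider the chain that resamples the choice and, if the choice is unchanged, also resamples the chosen letter. It is symmetric, irreducible and aperiodic. Let $F$ be the average of $f$ over the vertex letters, and let $G$ be the indicator of the event that $f_{R,z}$ has mean less than $\varepsilon'$. The value $G(\xi')$ depends only on the choices in $\xi'$ and on letters that $\xi'$ shares with $\xi$. Hence
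\[ \E[F(\xi)G(\xi')]=\E[FG]\le\varepsilon'. \]
If $\varepsilon'$ is small enough and $m$ is large enough, then Theorem \ref{thm:dmr} shows that $\E G<0.1$.

We next show that, for any given $m'$, the function $f_{R,z}$ is $m'$-regular with probability at least $0.9$ if $m$ is large enough. Write $f=g+h$, where $g$ is the part of degree at most $d$. The expected Fourier weight of $h_{R,z}$ in degrees at most $m'$ is
\[ \sum_{|S|>d}\hat f(S)^2\Pr(\text{at most $m'$ positions of $S$ remain free}). \]
This tends to $0$ uniformly as $d\to\infty$. Indeed, all vertices of $S$ remain free, and each pair of sides that meets $S$ independently contributes a free position with probability at least $1/2$. Fix $d$ so that the weight is at most $1/(4m')$ with probability at least $0.95$. Let $g_i$ be the sum of the terms of $g$ that involve position $i$. If $i$ remains free, then the Fourier weight of $g_{R,z}$ on the sets containing $i$ is $\E[g_i^2\mid R,z]$. For $m\ge d$, Bonami's inequality gives
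\[ \E\sum_i\E[g_i^2\mid R,z]^2\le\sum_i\E g_i^4\le9^d\sum_i(\E g_i^2)^2\le\frac{9^dd}{m}. \]
For large $m$, therefore, all these weights are at most $1/(4m')$ with probability at least $0.95$. The two events together imply that $f_{R,z}$ is $m'$-regular.

Both conclusions also apply to $f'_{R,-z}$. With probability at least $0.6$, then, both restricted functions are $m'$-regular and have means at least $\varepsilon'$. Average them over the vertex letters that lie in no group. If $m'$ was chosen large enough in terms of $\varepsilon'$, then Theorem \ref{thm:dmr}, applied to the chain on the groups, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stability}]
Suppose that the result is false. Then there are $\varepsilon_1>0$ and intersecting families $\A_n\subseteq\T_n$, for infinitely many $n$, such that $\liminf|\A_n|/C_{n-2}\ge1/4$ and $|\A_n\setminus\T_n(v)|>\varepsilon_1C_{n-2}$ for all $v$. Let $f_n=f_{\A_n}$.

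By Lemma \ref{lem:regularity}, there are closed sets $J_1^n\subseteq J_2^n\subseteq\cdots$ such that $J_m^n$ satisfies the conclusion of that lemma for $f_n$ and $m$, its size is bounded in terms of $m$, and $J_{m+1}^n$ contains every position within two places of $J_m^n$. Number the positions in the order in which they enter these sets. By a diagonal argument, we pass to a subsequence along which, for each $m$, the following are eventually constant: the size of $J_m^n$, the list of its members that are sides, and the list of pairs of its members of which the second immediately follows the first. We may then identify $J_m^n$ with a fixed set $J_m$ for large $n$. The union $J$ of the sets $J_m$ is a disjoint union of two-way infinite sequences of alternating vertices and sides. A \emph{segment} is a finite interval of one of these sequences that begins and ends with distinct sides.

We may also assume that the mean of $(f_n)_\alpha$ converges to a limit $g_m(\alpha)$ for all $m$ and all $\alpha\in\{+,-\}^{J_m}$. Under the uniform product measure on $\{+,-\}^J$, the functions $g_m$ form a bounded martingale. Let $g$ be its limit, and let $Z=\{g>0\}$.

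Let $(T,\omega)$ be the pair from Lemma \ref{lem:sample}. We claim that, for every event $B$ determined by finitely many positions of $J$,
\begin{equation}\label{eq:transfer}
\limsup_{n}\Pr(T\in\A_n,\ \omega\in B)\le\Pr(Z\cap B).
\end{equation}
Indeed, apply the first estimate of that lemma to $B\cap\{g_m>\varepsilon\}$ and the second to $\{g_m\le\varepsilon\}$. This bounds the left side by $\Pr(B\cap\{g_m>\varepsilon\})+K\sqrt\varepsilon$. Now let $m\to\infty$ and then $\varepsilon\to0$. In particular, $\Pr(Z)\ge1/4$.

For $\zeta\in\{+,-\}^J$ and a finite set $I\subseteq J$, let $\zeta^I$ be obtained by negating every letter of $\zeta$ outside $I$. We claim that, after a null set is deleted from $Z$,
\begin{equation}\label{eq:limit}
\text{if $\zeta,\zeta^I\in Z$, then some segment carries a code in both $\zeta$ and $\zeta^I$.}
\end{equation}
Fix $I$, and let $B_I$ be the set of $\zeta$ for which there is no such segment. By Lemma \ref{lem:code}, both ends of such a segment lie in $I$. Fix $\varepsilon>0$. Take $m$ large enough for Lemma \ref{lem:counting}, and so large that $J_{m-1}$ contains $I$ and every segment with both ends in $I$. Then $B_I$ is determined by $J_m$.

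Suppose that $\alpha\in\{+,-\}^{J_m}$ lies in $B_I$, and that $(f_n)_\alpha$ and $(f_n)_{\alpha^I}$ are both $m$-regular with means at least $\varepsilon$. Let $(\omega,\omega')$ be the random pair that extends $\alpha$ and $\alpha^I$. By Lemma \ref{lem:counting}, with probability at least $c$ both words describe members of $\A_n$, and so one of the cases of Lemma \ref{lem:common} occurs. Every unguarded agreement lies in $I$. We show that each case has probability $o(1)$ as $n\to\infty$, with $m$ fixed.

Fixing the letters on $J_m$ multiplies probabilities by at most $2^{|J_m|}$, so case (a) has probability $o(1)$ by \eqref{eq:coreprob}. In case (b), the arc is one of at most $|I|^2$ arcs whose first and last sides are in $I$. It does not correspond to a segment, since $\alpha\in B_I$. Its length $\ell$ therefore tends to infinity, and its text in $\omega$ is a code with probability $O(4^{-\ell}C_{\ell-1})=o(1)$. For case (c), fix $a$ and $b$ and condition on $R$. The letters of the two texts are independent and uniform, apart from those in $J_m$ and those in the at most two groups that contain $a$ or $b$. Hence case (c) has probability
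\[ O\Big(n4^{-n}\sum_{\ell=1}^{n-1}C_{\ell-1}C_{n-\ell-1}\Big)=O(n4^{-n}C_{n-1})=o(1). \]

Thus no such $\alpha$ exists when $n$ is large. It follows that
\[ \E[1_{B_I}(\zeta)g_m(\zeta)g_m(\zeta^I)]\le\varepsilon+2/m. \]
Letting $m\to\infty$ and then $\varepsilon\to0$, we see that $\{\zeta\in B_I\colon\zeta,\zeta^I\in Z\}$ is null. Deleting these countably many sets from $Z$ gives \eqref{eq:limit}.

Let $U$ be the set of points that can be obtained from a point of $Z$ by altering finitely many vertex letters and changing finitely many side letters to $+$. Define $L$ in the same way, with side letters changed to $-$. If $\zeta,-\zeta\in U$, then $Z$ has two points that are opposite in all but finitely many positions and have no common $+$ on a side. This contradicts \eqref{eq:limit}, since a code on a segment begins with $+$. Hence $\Pr(U)\le1/2$. Similarly, $\Pr(L)\le1/2$. The set $U$ is increasing and $L$ is decreasing in each letter. Harris's inequality extends to $\{+,-\}^J$ by martingale convergence, so
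\[ 1/4\le\Pr(Z)\le\Pr(U\cap L)\le\Pr(U)\Pr(L)\le1/4. \]
Therefore, up to null sets, $Z=U\cap L$ and each of $U$ and $L$ contains exactly one of $\zeta$ and $-\zeta$.

Let $u_i$ and $l_i$ be the probabilities that position $i$ is \emph{pivotal} for $U$ and for $L$, that is, that changing its letter changes membership. Both vanish if $i$ is a vertex. Applying Harris's inequality conditionally on the letter at $i$, we obtain
\[ \Pr(U\cap L)\le\Pr(U)\Pr(L)-u_il_i/4. \]
Thus the sets $I_U=\{i\colon u_i>0\}$ and $I_L=\{i\colon l_i>0\}$ are disjoint. The Walsh expansions of $1_U$ and $1_L$ show that, up to null sets, $U$ is determined by $I_U$ and $L$ by $I_L$. In particular, $I_U$ and $I_L$ are non-empty.

Take $i\in I_U$ and $j\in I_L$. With positive probability, $i$ has the letter $+$ and is pivotal for $U$, while $j$ has the letter $-$ and is pivotal for $L$. This event is independent of the vertex letters. For almost every $\zeta$ in it, we have $\zeta\in U\cap L$, and changing the letters at $i$ and $j$ gives a point in neither set. The negative of that point is $\zeta^{\{i,j\}}$, so $\zeta,\zeta^{\{i,j\}}\in Z$. By \eqref{eq:limit}, there is a segment from $i$ to $j$, and it carries a code in $\zeta$. For some choice of its side letters, then, this segment carries a code whatever its vertex letters are. Since a code has sum $\pm1$, the segment has only one vertex. Hence $j$ is the side that follows $i$.

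As this holds for all $i\in I_U$ and $j\in I_L$, both sets are singletons. Up to a null set, $Z$ is the event that two consecutive sides $i$ and $j$ have the letters $+$ and $-$. Let $v$ be the vertex between these sides in the $n$-gon. By Lemma \ref{lem:scheme}, a word with these two letters fits only members of $\T_n(v)$. Applying \eqref{eq:transfer} to the complementary event gives $|\A_n\setminus\T_n(v)|=o(C_{n-2})$, a contradiction.
\end{proof}

\bigskip

It remains to prove Theorem \ref{thm:expansion}. Every triangulation of a $k$-gon has a \emph{central} triangle, whose vertices divide the boundary into arcs of length at most $k/2$: make the polygon regular and take a triangle that contains its centre.

\begin{lemma}\label{lem:avoid}
Let $3\le k\le n$, and let $F$ be a set of pairwise non-crossing diagonals of a $k$-gon. There are at least $2^ke^{-O(\log^2n)}$ triangulations of the $k$-gon that avoid $F$ and whose dual trees have $O(\log n)$ leaves.
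\end{lemma}

\begin{proof}
Extend $F$ to a triangulation. If $k<12$, then its rotation by one step avoids $F$. Otherwise, the longest side $uv$ of its central triangle divides the boundary into arcs of length at least $k/3$. Let $j=\lfloor k/3\rfloor-1$, and label the vertices around $u$ as $-j,\dots,j$, with $u=0$. Draw the diagonal from $-j$ to $j$, and triangulate the part containing $u$ by diagonals that join a negative vertex to a positive one. All these diagonals cross $uv$, so they are not in $F$. There are $\binom{2j-2}{j-1}\ge2^{2j-1}/(2n)$ choices. Each of them removes $2j-1$ vertices and creates at most one leaf. The remaining polygon has at most $3k/4$ vertices, and we repeat the argument in it. The process ends after $O(\log n)$ rounds.
\end{proof}

For a distribution $P$ on a finite set $\Omega$, let $D(P)=\log|\Omega|-H(P)$ be its relative entropy with respect to the uniform distribution. We use the same notation for random variables. We need the chain rule, convexity, data processing, and the standard inequalities
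\begin{equation}\label{eq:entropy}
\Big(\sum_{w}\Big|P(w)-\frac1{|\Omega|}\Big|\Big)^2\le2D(P),\qquad P(S)\log\frac{|\Omega|}{|S|}\le D(P)+\log2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:expansion}]
We may assume that $v=n$. Write $|\B|=e^{-\Lambda}C_{n-2}$. By taking $\varepsilon_0$ small, we may assume that $\Lambda$ exceeds any required absolute constant. Let $\N$ be the family of members of $\T_n(n)$ that are disjoint from some member of $\B$. We encode a random member of $\B$, construct from it a word of smaller relative entropy, and decode that word into members of $\N$.

Choose $T\in\B$ uniformly, and fix a central triangle of $T$. The three branches of the dual tree at this triangle have $n-3$ triangles in total and at most $n/2-1$ each, so at least $n^2/5$ strips of $T$ contain it. Choose one of these uniformly. Give its tips the letter $+$ and its other vertices independent uniform letters. The resulting word $\omega$ describes $T$, and its core arcs have length at most $n/2$. Hence
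\begin{equation}\label{eq:short}
\text{if $ab\in T$ and $[a,b]$ has length less than $n/2$, then $\omega$ permits $(a,b)$.}
\end{equation}
Given $\omega$, there are at most $k2^{k-5}$ possibilities for these choices, where $k=k(\omega)$. Thus
\[ H(\omega)\ge\log|\B|+\log(n^2/5)+\E\big[(k-2)\log2-\log(k2^{k-5})\big], \]
and so $D(\omega)\le\Lambda+\log(\E k/\sqrt n)+O(1)$.

Let $w_i=(x_i,y_{i+1})$, let $P_i$ be the conditional distribution of $w_i$ given $w_n,\dots,w_{i+1}$, and let $\delta_i=\sum_w|P_i(w)-1/4|$. Then
\[ \sum_i\E D(P_i)=D(\omega)\qquad\text{and}\qquad\sum_i\E\delta_i^2\le2D(\omega). \]
In particular, $\E k\le\E s(\omega)\le2\sum_i\E\delta_i\le\sqrt{8nD(\omega)}$. Therefore, $D(\omega)\le\Lambda+\frac12\log D(\omega)+O(1)$, which gives $D(\omega)\le1.001\Lambda$.

We now construct a word $\omega'$ by choosing $w_i'=(x_i',y_{i+1}')$ for $i=n,n-1,\dots,1$. Let $\gamma=200/\sqrt n$. Put $w_n'=(-,-)$ and $w_{n-1}'=(+,-)$. For $i\le n-2$, call step $i$ \emph{blocked} if $x_{i+1}=x_{i+1}'$, and proceed as follows, with fresh randomness at each step.
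\begin{enumerate}
\item[(i)] If the step is blocked, let $x_i'=-x_i$, and let $y_{i+1}'$ be an independent letter of mean $\gamma$.

\item[(ii)] If the step is not blocked and $\delta_i>1/10$, choose $w_i'$ according to row $w_i$ of the table
\[
\begin{array}{c|cccc}
 & (+,+) & (+,-) & (-,+) & (-,-)\\ \hline
(+,+) & 0 & 0 & 1/2 & 1/2\\
(+,-) & 0 & 1/2 & 1/4 & 1/4\\
(-,+) & 1/2 & 1/4 & 1/8 & 1/8\\
(-,-) & 1/2 & 1/4 & 1/8 & 1/8
\end{array}
\]

\item[(iii)] If the step is not blocked and $\delta_i\le1/10$, let $q=P_i(x_i=+)$. Put $x_i'=-x_i$, with two exceptions. If $q\le1/2$ and $x_i=-$, put $x_i'=-$ with probability $(1/2-q)/(1-q)$. If $q>1/2$ and $w_i=(+,-)$, put $w_i'=(+,-)$ with probability $(q-1/2)/P_i(+,-)$. This makes $x_i'$ uniform given the earlier steps. Whenever $y_{i+1}'$ has not been set, choose it with probabilities that make it independent of $x_i'$ and of mean $\gamma$, given the earlier steps. This is possible because $q-1/2\le1/20<(1-\gamma)/4$.
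\end{enumerate}

For $i\ne n-1$, the letters $x_i$ and $x_i'$ can both be $+$ only if $y_{i+1}=y_{i+1}'=-$ and $x_{i+1}\ne x_{i+1}'$. The only pair $(n-1,b)$ permitted by $\omega'$ is the ear at $n$, which is not in $T$. By \eqref{eq:both},
\begin{equation}\label{eq:safe}
\text{if $ab\in T$, then $(a,b)$ is not permitted by both $\omega$ and $\omega'$.}
\end{equation}

In rule (iii) we have $|q-1/2|\le\delta_i/2$ and $P_i(w)\ge1/5$ for all $w$, so the two exceptional probabilities are at most $5\delta_i/2$. In rule (ii), each row gives $x_i'=x_i$ with probability at most $1/2$. Consequently,
\begin{equation}\label{eq:blocked}
\Pr(\text{step $i$ is blocked}\mid\omega)\le\min\{1/2,\,5\delta_{i+1}\}\quad\text{for $i\le n-3$.}
\end{equation}

Given the earlier steps of both words, $w_i$ still has distribution $P_i$. Let $Q_i$ be the distribution of $w_i'$ under the same conditioning. Under rule (i), $D(Q_i)\le D(P_i)+\gamma^2$. Under rule (iii), $D(Q_i)\le\gamma^2$. The matrix in rule (ii) is doubly stochastic, and each of its rows is at least $1/4$ times the first row. It is therefore a mixture in which a kernel that ignores its input has weight $1/4$. By joint convexity of relative entropy and data processing, $D(Q_i)\le\frac34D(P_i)$ under this rule. Since $P_i$ is a function of $\omega$, \eqref{eq:blocked} gives
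\begin{equation}\label{eq:gain}
D(\omega')\le\sum_i\E D(Q_i)\le\tfrac78D(\omega)+n\gamma^2+O(1)\le0.88\Lambda.
\end{equation}
For each possible value of $\omega'$, fix a pair $(T,\omega)$ that can produce it. We decode in one of two ways, according to the size of $\Lambda$.

Suppose first that $\Lambda>n^{1/4}$. By \eqref{eq:gain}, $\omega'$ has at least $4^ne^{-0.88\Lambda}$ possible values. Fix three \emph{anchors}, vertices other than $n$ that divide the boundary into arcs of length less than $n/2$. Given a value of $\omega'$, start with the sides, regarded as arcs that carry codes. Whenever two consecutive arcs $[a,b]$ and $[b,c]$ carry codes of signs $+$ and $-$ and $b$ is not an anchor, draw the triangle $abc$ and merge the arcs. The new arc carries a code of sign $y_b'$. Do this first with $b=n$, so that the ear at $n$ is drawn. By \eqref{eq:short} and \eqref{eq:safe}, no diagonal of $T$ is ever drawn. When the process stops, a polygon with some number $k\ge3$ of vertices remains. Triangulating it by Lemma \ref{lem:avoid} gives at least $2^ke^{-O(\log^2n)}$ members $T'$ of $\N$.

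Given $T'$, the remaining polygon corresponds to a subtree of the dual tree with $O(\log n)$ leaves, so there are $e^{O(\log^2n)}$ possibilities for it. Given also this polygon, $\omega'$ is determined by the letters on its $k$ vertices and the signs of its $k$ arcs. Between two anchors, these signs are a run of minuses followed by a run of pluses. Hence there are at most $n^32^k$ possibilities for $\omega'$. Counting with weight $2^{-k}$, we obtain
\[ |\N|\ge4^ne^{-0.88\Lambda-O(\log^2n)}>|\B|. \]

Now suppose that $\Lambda\le n^{1/4}$. Let $e_i$ be the difference between $\gamma$ and the mean of $x_i'+y_{i+1}'$ under $Q_i$. We have $|e_i|\le\delta_i$ under rule (i), $|e_i|\le3\le300\delta_i^2$ under rule (ii), and $e_i=0$ under rule (iii). By \eqref{eq:blocked},
\[ \E\sum_i|e_i|\le\sum_{i\le n-3}\E(5\delta_i\delta_{i+1}+300\delta_i^2)+O(1)=O(n^{1/4}). \]
The variables $x_i'+y_{i+1}'$, centred by their conditional means, are martingale differences of variance at most $4$. By Markov's and Kolmogorov's inequalities, with probability at least $0.98$ we have $\sum_i|e_i|\le\sqrt n$ and the martingale stays within $20\sqrt n$ of $0$. In that case, the sum of $x_i'+y_{i+1}'$ over any cyclic interval of at least $n/2$ indices is at least $\gamma n/2-61\sqrt n=39\sqrt n$. Let $S$ be the set of possible values of $\omega'$ that have this last property. By \eqref{eq:entropy} and \eqref{eq:gain}, $|S|\ge4^ne^{-0.9\Lambda}$.

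By Lemmas \ref{lem:code} and \ref{lem:scheme}, each $\omega'\in S$ has a scheme with $k\ge\sqrt n$ core vertices, whose core arcs all have length less than $n/2$, and which contains the ear at $n$. Call a core vertex \emph{bad} if its two neighbours in the core are joined by a diagonal of $T$. No two consecutive core vertices are bad. Choose a uniformly random strip on the core and one of its tips. This tip is uniform, so it is bad with probability at most $1/2$. Given this tip, the position of the other has a shifted binomial distribution, which changes by $o(1)$ in total variation when moved by one step. So the other tip is bad with conditional probability at most $1/2+o(1)$. Thus at least $k2^{k-5}/5$ strips have no bad tip.

Let $T'$ be obtained by completing the scheme with such a strip, and suppose that $T'$ has a diagonal in common with $T$. If the diagonal is outer for $\omega'$, then \eqref{eq:short} and \eqref{eq:safe} give a contradiction. If it is inner, order it as a pair $(a,b)$ permitted by $\omega$. By \eqref{eq:safe}, $\omega'$ does not permit $(a,b)$, so $b=a+2$ and $a+1$ is a bad tip. This is again a contradiction. Therefore, $T'\in\N$.

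Each $T'$ contains fewer than $n^2$ strips, and $T'$ together with a strip on $k$ vertices leaves at most $2^k$ possibilities for $\omega'$. Counting with weight $2^{-k}$ once more, we obtain
\[ |\N|\ge\frac1{n^2}\sum_{\omega'\in S}\frac{k(\omega')}{160}\ge\frac{4^ne^{-0.9\Lambda}}{160\,n^{3/2}}>e^{-\Lambda}C_{n-2}=|\B|, \]
as required.
\end{proof}

\end{document}
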